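# Rigorous Bounds on the Magnetization Curve and the Critical Exponent β of Ising Models from an Exact Network Representation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The magnetization of the Ising model has no known closed form above two dimensions, and a formula recently proposed by Ding comes without error control. This study maps an arbitrary Ising ferromagnet onto a network with an exact balance equation and derives two differential inequalities from it. The first gives the exponent inequality $\beta\delta\ge 3/2$. Combined with a recent estimate at the critical point, it shows that the spontaneous magnetization in three dimensions is at most $C(1-T/T_c)^{3/10}$. This raises the lower bound on $\beta$ from $1/4$ to $3/10$; the numerical value is $0.3264$. The second shows that, on every transitive lattice and in every nonnegative field, the magnetization is at least the Curie–Weiss magnetization at the same $T/T_c$. No larger bound holds on all lattices.

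## I. Introduction

The spontaneous magnetization $m^*(T)$ is the basic measure of order in a ferromagnet. Near the transition it is expected to behave as $(1-T/T_c)^\beta$, while at $T_c$ a small field $h$ should produce a magnetization of order $h^{1/\delta}$. On the square lattice $m^*$ is known exactly [1]. By sorting lattice sites into the nodes of a network, Y. Ding [2] arrived heuristically at the following extension to $\mathbb Z^d$:

$$
m_D=\Big(1-\sinh^{-2d}\frac{2(d-1)}{T}\Big)^{\beta_d},\qquad \beta_2=\tfrac18,\quad \beta_3=\tfrac13,\quad \beta_d=\tfrac12\ \ (d\ge4). \tag{1}
$$

For $d=3$ its transition point lies within 0.7% of the numerical one, and its exponent is close to the conformal bootstrap value $0.3264$ [3].

Much less has been proved. Aizenman, Barsky and Fernández [4] showed that $\beta\le1/2$. Duminil-Copin and Tassion [5] improved their bound to $m^*\ge\sqrt{1-(T/T_c)^2}$. For $d\ge5$ one has $\beta=1/2$ and $\delta=3$ [6]. For $d=3$ the transition is continuous [7], and $4.359<T_c<4.621$ [8]. Power-law upper bounds in three dimensions are very recent [9,10]. The estimates of Li, Mei and Xia [10], which build on work of Huang, imply $\delta\le5$. The classical extrapolation argument [4,6] then gives $\beta\ge1/4$, the best exponent that I know to follow from the literature.

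In this study I construct a different network, for which the balance of weights is an identity. On $\mathbb Z^3$ the outcome is

$$
\sqrt{3\,\frac{T}{T_c}\Big(1-\frac{T}{T_c}\Big)}\ \le\ m^*(T)\ \le\ C\Big(1-\frac{T}{T_c}\Big)^{3/10}\qquad(0<T<T_c). \tag{2}
$$

Both sides come from theorems valid on every transitive lattice. Theorem 1 gives $\beta\delta\ge3/2$, an Ising counterpart of Newman's inequality $\beta\delta\ge2$ for percolation [11]. Theorem 2 is the optimal form of the lower bounds of [4,5].

The construction borrows the duplication of spins from Lebowitz [12], and it resembles the random-walk representation of Brydges, Fröhlich and Spencer [13]. Duplication was combined with a maximum principle, for another purpose, in [14]. Comparing a model in a field with a zero-field model at weaker coupling has a precedent in Vanneuville's work on percolation [15].

## II. Theory

Section A defines the nodes and their weights. Section B derives the balance equation and the two differential inequalities. Section C integrates them.

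### A. network node

Let $\Lambda$ be a finite set with couplings $\mathbf K=(K_{xy})\ge0$ on unordered pairs and fields $\mathbf h=(h_x)\ge0$. A configuration $\sigma\in\{\pm1\}^\Lambda$ has weight

$$
\exp\Big(\sum_{\{x,y\}}K_{xy}\sigma_x\sigma_y+\sum_x h_x\sigma_x\Big).
$$

The effective field at $x$ is $H_x=\operatorname{artanh}\langle\sigma_x\rangle$.

I use three standard facts [16,17]. Correlations increase with the couplings and with nonnegative fields (Griffiths). Magnetizations increase with arbitrary real fields (FKG). They are concave in a uniform nonnegative field (GHS). I also use the inequality of J. Ding, Song and Sun [18, Theorem 1.1]: for every real field $\mathbf g$ and every $\mathbf h\ge0$,

$$
\langle\sigma_y\rangle_{\mathbf g+\mathbf h}-\langle\sigma_y\rangle_{\mathbf g-\mathbf h}\le2\langle\sigma_y\rangle_{\mathbf h}. \tag{3}
$$

A *node* is a pair $(A,x)$ with $x\in A\subset\Lambda$. For $\tau\in\{\pm1\}^A$, let $Z_A(\tau)$ be the total weight of the configurations equal to $\tau$ on $A$, and put

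$$
W_A(\tau)=Z_A(\tau)Z_A(-\tau),\qquad F_A(\tau)=\frac12\ln\frac{Z_A(\tau)}{Z_A(-\tau)}.
$$

Thus $W_A$ describes two copies of the model that disagree everywhere on $A$. Introduce the operators

$$
\mathcal S=\sum_z\frac{\partial}{\partial h_z},\qquad
\mathcal E=\sum_{e}K_e\frac{\partial}{\partial K_e},\qquad
\mathcal N=1-\sum_z h_z\frac{\partial}{\partial h_z}.
$$

They measure the response to the field, the response to the temperature, and the departure from linear response. For a linear combination $\mathcal L$ of these with constant coefficients, the *weight* of a node is

$$
\Psi_{\mathcal L}(A,x)=\sum_{\tau}\tau_x\,W_A(\tau)\,\mathcal LF_A(\tau).
$$

Two cases can be evaluated at once. First, $F_{\{o\}}(\tau)=\tau_oH_o$, so

$$
\Psi_{\mathcal L}(\{o\},o)=2W_{\{o\}}(+)\,\mathcal LH_o. \tag{4}
$$

Second, suppose that all couplings at $x$ vanish. Then neither $W_A$ nor $F_A-h_x\tau_x$ depends on $\tau_x$, and summing over $\tau_x$ gives

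$$
\Psi_{\mathcal S}(A,x)=\sum_\tau W_A(\tau),\qquad \Psi_{\mathcal E}(A,x)=\Psi_{\mathcal N}(A,x)=0. \tag{5}
$$

### B. network model

For each $y\ne x$, link the node $(A,x)$ to the node $(A',y)$, where $A'=A\cup\{y\}$. When $y\notin A$, define for each $\tau\in\{\pm1\}^A$

$$
p_\pm=Z_{A'}(\tau,\pm),\qquad q_\pm=Z_{A'}(-\tau,\pm),\qquad Q=\sqrt{p_+p_-q_+q_-},
$$

where the last argument of $Z_{A'}$ is the spin at $y$. Define $b$ and $c$ by

$$
p_+/p_-=e^{2(b+c)},\qquad q_+/q_-=e^{2(b-c)}.
$$

Then

$$
p_\pm q_\pm=Qe^{\pm2b},\qquad p_\pm q_\mp=Qe^{\pm2c},\qquad W_A=2Q(\cosh2b+\cosh2c)\ge4Q. \tag{6}
$$

**Lemma 1 (balance equation).** *For every node $(A,x)$ and every $y\neq x$,*

$$
\frac{\partial\Psi_{\mathcal L}(A,x)}{\partial K_{xy}}=2\Psi_{\mathcal L}(A',y)+\mathbf 1_{y\notin A}\sum_\tau 2Q\,r_{\mathcal L}(b,c). \tag{7}
$$

*The source $r_{\mathcal L}$ is linear in $\mathcal L$, with*

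$$
r_{\mathcal S}=0,\qquad r_{\mathcal E}=\sinh2b,\qquad r_{\mathcal N}=\int_0^b\frac{2\sinh^22u}{\cosh2u+\cosh2c}\,du. \tag{8}
$$

*Proof.* Fix $\tau$ and write $\partial=\tau_x\,\partial/\partial K_{xy}$.

If $y\in A$, both $Z_A(\tau)$ and $Z_A(-\tau)$ depend on $K_{xy}$ only through the factor $e^{K_{xy}\tau_x\tau_y}$. Hence $\mathcal LF_A$ does not depend on $K_{xy}$, and $\partial W_A=2\tau_yW_A$. This gives (7).

Now let $y\notin A$. For $i,j\in\{\pm1\}$ we have $\partial p_i=ip_i$ and $\partial q_j=-jq_j$. Let $D$ be one of $\mathcal E$, $\mathcal S$ and $\sum_zh_z\,\partial/\partial h_z$. Then $\partial D=D\partial+\gamma\partial$, with $\gamma=1$ for $\mathcal E$ and $\gamma=0$ for the other two. Writing $[p,q]=q\,Dp-p\,Dq$, one finds

$$
2W_A\,DF_A=\sum_{i,j}[p_i,q_j],\qquad
\partial[p_i,q_j]=(i-j)[p_i,q_j]+\gamma(i+j)p_iq_j.
$$

Since $[p_i,q_{-i}]=2(W_{A'}DF_{A'})(\tau,i)$, it follows that

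$$
\partial(W_ADF_A)=2\sum_i i\,(W_{A'}DF_{A'})(\tau,i)+2\gamma Q\sinh2b.
$$

This settles $\mathcal S$, $\mathcal E$ and the derivative part of $\mathcal N$.

It remains to treat the identity operator. Put $a=\frac12\ln[\cosh(b+c)/\cosh(b-c)]$. Direct substitution gives

$$
\partial W_A=2(p_+q_--p_-q_+),\qquad W_A\,\partial F_A=2Q\sinh2b,\qquad F_{A'}(\tau,\pm)-F_A(\tau)=\pm b-a. \tag{9}
$$

With (6), these yield

$$
\partial(W_AF_A)-2\sum_i i\,(W_{A'}F_{A'})(\tau,i)=2Q\big(\sinh2b-2b\cosh2c+2a\sinh2c\big).
$$

The last bracket vanishes at $b=0$. Because $\partial a/\partial b=\sinh2c/(\cosh2b+\cosh2c)$, its derivative in $b$ is $2\sinh^22b/(\cosh2b+\cosh2c)$. It therefore equals $r_{\mathcal N}$. ∎

The denominator in (8) lies between $\cosh2u+1$ and $(\cosh2u+1)\cosh^2c$. Hence, for $b\ge0$,

$$
\frac{\sinh2b-2b}{\cosh^2c}\ \le\ r_{\mathcal N}\ \le\ \sinh2b-2b. \tag{10}
$$

So for small $b$ the thermal source is linear in $b$ and the nonlinear source is cubic. The two sides of (10) will produce the two sides of (2).

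**Lemma 2.** *For $y\notin A$ and every $\tau$, one has $0\le b\le H_y$ and $|c|\le\sum_zK_{yz}$.*

*Proof.* Fixing the spins on $A$ to $\pm\tau$ leaves a model on $\Lambda\setminus A$ with fields $\mathbf h\pm\mathbf g$, where $g_z=\sum_{u\in A}K_{uz}\tau_u$. Its effective field at $y$ is $b\pm c$. Both values lie within $\sum_zK_{yz}$ of $h_y$, which bounds $c$.

Let $\mathbf g'$ be $\mathbf g$ with $c$ subtracted at $y$. Both $\mathbf h+\mathbf g'$ and $\mathbf h-\mathbf g'$ then produce the effective field $b$ at $y$. By spin reversal,

$$
2\tanh b=\langle\sigma_y\rangle_{\Lambda\setminus A,\,\mathbf g'+\mathbf h}-\langle\sigma_y\rangle_{\Lambda\setminus A,\,\mathbf g'-\mathbf h}.
$$

This is nonnegative by FKG. By (3) it is at most $2\langle\sigma_y\rangle_{\Lambda\setminus A,\mathbf h}$, which is at most $2\tanh H_y$ by Griffiths' inequality. ∎

Let $\mathbf K^\lambda$ denote $\mathbf K$ with every coupling at $x$ multiplied by $\lambda\in[0,1]$. Integrating (7) over $\lambda$ gives

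$$
\Psi_{\mathcal L}(A,x;\mathbf K)=U_{\mathcal L}(A,x;\mathbf K)+2\sum_{y\ne x}K_{xy}\int_0^1\Psi_{\mathcal L}(A\cup\{y\},y;\mathbf K^\lambda)\,d\lambda, \tag{11}
$$

where the input at the node is

$$
U_{\mathcal L}(A,x;\mathbf K)=\Psi_{\mathcal L}(A,x;\mathbf K^0)+\sum_{y\notin A}K_{xy}\int_0^1\sum_\tau\big(2Q\,r_{\mathcal L}\big)\Big|_{\mathbf K^\lambda}\,d\lambda.
$$

**Lemma 3 (positivity).** *Fix $\mathbf h$, $\mathcal L$ and couplings $\mathbf K^*$. If $U_{\mathcal L}\ge0$ at every node for all $0\le\mathbf K\le\mathbf K^*$, then $\mathcal LH_o\ge0$ at $\mathbf K^*$ for every $o$.*

*Proof.* Write $\|\mathbf K\|=\sum_eK_e$. Let $\mu(t)$ be the largest negative part of $\Psi_{\mathcal L}$ over all nodes and all $0\le\mathbf K\le\mathbf K^*$ with $\|\mathbf K\|\le t$. This function is bounded and nondecreasing.

Since $\|\mathbf K^\lambda\|=\|\mathbf K\|-(1-\lambda)\sum_yK_{xy}$, Eq. (11) implies $\mu(t)\le2\int_0^t\mu(u)\,du$. Gronwall's lemma gives $\mu=0$, and (4) completes the proof. ∎

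Define $\kappa(u)=1-2u/\sinh2u$, which increases from $\kappa(0)=0$.

**Proposition 4 (differential inequalities).** *Let $o$ be a site of a finite ferromagnet with $\mathbf h\ge0$.*

*(i) If $k\ge\max_x\sum_yK_{xy}$ and $0<\alpha\le\frac12$, then*

$$
\alpha\,\mathcal EH_o\le(\cosh^2k)\,\mathcal NH_o+\tfrac13e^{2k}\alpha^{3/2}\,\mathcal SH_o. \tag{12}
$$

*(ii) If $B\ge\max_xH_x$, then*

$$
\mathcal NH_o\le\kappa(B)\,\mathcal EH_o. \tag{13}
$$

*Proof.* Both hypotheses persist when couplings are lowered. By Lemma 3, it suffices to check that the inputs are nonnegative.

(i) Put $\varepsilon=\frac13e^{2k}\alpha^{3/2}$ and $\mathcal L=(\cosh^2k)\mathcal N-\alpha\mathcal E+\varepsilon\mathcal S$. With $u=2b\ge0$, Lemma 2 and (10) give

$$
r_{\mathcal L}\ge(1-\alpha)\sinh u-u\ge\frac{u^3}{12}-\alpha u\ge-\frac43\alpha^{3/2}.
$$

By (6), $2Qr_{\mathcal L}\ge-\frac23\alpha^{3/2}W_A$. Also $W_A(\tau;\mathbf K^\lambda)\le e^{2k\lambda}W_A(\tau;\mathbf K^0)$. Using (5) for the first term of the input,

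$$
U_{\mathcal L}\ge\Big(\varepsilon-\frac23\alpha^{3/2}\int_0^1ke^{2k\lambda}\,d\lambda\Big)\sum_\tau W_A(\tau;\mathbf K^0)\ge0.
$$

(ii) Put $\mathcal L=\kappa(B)\mathcal E-\mathcal N$. The first term of the input vanishes by (5). Lemma 2 and (10) give $r_{\mathcal L}\ge(\kappa(B)-\kappa(b))\sinh2b\ge0$. ∎

### C. phase transition

A *transitive lattice* is a countably infinite set with couplings $J_{xy}\ge0$ that are invariant under a transitive group and satisfy $0<|J|=\sum_yJ_{xy}<\infty$. The nearest-neighbor model on $\mathbb Z^d$ has $|J|=2d$.

Take $K_{xy}=KJ_{xy}$ with $K=1/T$, and a uniform dimensionless field $h$. For $h>0$, let $m(K,h)$ be the increasing limit of $\langle\sigma_o\rangle$ over finite volumes with free boundary conditions. Set $m^*=m(K,0)=\lim_{h\downarrow0}m(K,h)$ and $K_c=1/T_c=\inf\{K:m^*>0\}$.

The first inequality of Proposition 4 exchanges a change of temperature for a field.

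**Theorem 1.** *On a transitive lattice, let $K=K_ce^{\alpha}<\infty$ with $0<\alpha\le\frac12$, and let $k=K|J|$. Then*

$$
\operatorname{artanh}m(K,0)\le e^{\cosh^2k}\,\operatorname{artanh}m\big(K_c,\ e^{2k}\alpha^{3/2}\big). \tag{14}
$$

*In particular, $\beta\delta\ge3/2$ whenever these exponents exist.*

*Proof.* Work in a finite volume, with $\varepsilon=\frac13e^{2k}\alpha^{3/2}$. For $0\le u\le1$, let $H(u)$ be the effective field at $o$ at coupling $Ke^{-\alpha u}$ and field $\varepsilon(1+u)$. By (12),

$$
H'(u)=-\alpha\,\mathcal EH_o+\varepsilon\,\mathcal SH_o\ge-(\cosh^2k)\,\mathcal NH_o\ge-(\cosh^2k)\,H(u),
$$

where the last step uses $\partial H_o/\partial h_z\ge0$. Hence $H(0)\le e^{\cosh^2k}H(1)$. Pass to infinite volume, and use $m(K,0)\le m(K,\varepsilon)$ and $m(K_c,2\varepsilon)\le m(K_c,3\varepsilon)$. ∎

The second inequality compares the model in a field with a zero-field model at a higher temperature.

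**Lemma 5.** *In a finite ferromagnet with $\mathbf h\ge0$, let $B\ge\max_xH_x$ be positive and put $\theta=(\tanh B)/B$. Then*

$$
H_o(\mathbf K,\mathbf h)\ge\sum_xh_x\langle\sigma_o\sigma_x\rangle_{\theta\mathbf K,\,0}. \tag{15}
$$

*Proof.* By continuity we may assume $B>\max_xH_x$. The function $f(u)=u\coth u$ satisfies $uf'(u)/f(u)=\kappa(u)$. For $0<s\le1$, define

$$
\phi_x(s)=\frac1s\,H_x\Big(\frac{f(sB)}{f(B)}\,\mathbf K,\ s\mathbf h\Big).
$$

Then $s^2\phi_x'(s)=\kappa(sB)\,\mathcal EH_x-\mathcal NH_x$. By (13), this is nonnegative whenever $\max_z\phi_z(s)\le B$.

Suppose that $\max_z\phi_z(s)\ge B$ for some $s$, and let $s_0<1$ be the largest such value. Every $\phi_x$ is then nondecreasing on $[s_0,1]$, so $\phi_x(s_0)\le\phi_x(1)<B$, a contradiction. Thus $\phi_o$ is nondecreasing on $(0,1]$. Its limit at $s=0$ is the right side of (15). ∎

To locate $K_c$ in (15), I need a bound on the zero-field susceptibility $\chi(K)=\sum_x\langle\sigma_o\sigma_x\rangle_{K,0}$. The following variant of a classical estimate [19] is included with its proof.

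**Lemma 6.** *On a transitive lattice, $\chi(K)=\infty$ for $K>K_c$, and $1/\chi(K)\le1-K/K_c$ for $0<K\le K_c$.*

*Proof.* The GHS inequality gives $m(K,h)\le h\chi(K)$, which proves the first claim. The second is trivial if $K_c=\infty$, so assume $K_c<\infty$.

Work at zero field in a finite volume, with $G(x,y)=\langle\sigma_x\sigma_y\rangle$. A current $n$ assigns a nonnegative integer to each pair $e$ and has weight $\prod_eK_e^{n_e}/n_e!$. Its sources are the sites of odd total current. Let $\Sigma_X[\cdot]$ denote the weighted sum over pairs $(n_1,n_2)$ with source sets $X$ and $\emptyset$, normalized by $\Sigma_\emptyset[1]=1$. For $o\ne z$ and $e=\{x,y\}$, the switching lemma [17,19] gives

$$
\frac{\partial G(o,z)}{\partial K_e}=\Sigma_{\{o,z\}\triangle e}[\mathbf 1_{x\nleftrightarrow y}],\qquad
G(o,v)G(v,z)=\Sigma_{\{o,z\}}[\mathbf 1_{o\leftrightarrow v}],
$$

where connections refer to $n_1+n_2$.

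Multiplying the first sum by $K_e$ amounts to raising $n_1(e)$ from 0 to 1. The sources become $\{o,z\}$, and $e$ becomes a bridge, which by parity separates $o$ from $z$. All such bridges lie on one self-avoiding path from $o$ to $z$. Their number is therefore at most the number of sites $v\ne z$ connected to $o$, and

$$
\mathcal E\,G(o,z)\le\sum_{v\ne z}G(o,v)G(v,z).
$$

Summing over $z$ shows that $X=\max_o\sum_zG(o,z)$, a locally Lipschitz function of $K$, obeys $KX'\le X(X-1)$ almost everywhere. So $(1-1/X)/K$ is nonincreasing. As the volume grows, $X$ increases to $\chi$. For $K\le K_c<K'$ this gives $(1-1/\chi(K))/K\ge1/K'$. Let $K'\downarrow K_c$. ∎

Let $m_W(r,h)$ be the Curie–Weiss magnetization, that is, the largest solution of $m=\tanh(rm+h)$.

**Theorem 2.** *On every transitive lattice, for all $T>0$ and $h\ge0$,*

$$
m_W(T_c/T,\,h)\ \le\ m(1/T,\,h)\ \le\ m_W(|J|/T,\,h). \tag{16}
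$$

The upper bound is classical [20]. The new statement is the lower bound.

*Proof.* Let $h>0$ and $m=m(K,h)$. Every finite-volume magnetization is at most $m$.

For the upper bound, take $A=\{o\}$. Equations (6) and (9) and Lemma 2 give $\partial H_o/\partial K_{oy}\le\tanh b\le m$. Turning on the couplings at $o$ therefore yields $\operatorname{artanh}m\le h+K|J|m$.

For the lower bound, apply Lemma 5 with $B=\operatorname{artanh}m$ and let the volume grow. This gives $h\,\chi(Km/B)\le B$. Since this susceptibility is finite, Lemma 6 shows that $Km/B\le K_c$ and

$$
\frac hB\le1-\frac{Km}{K_cB}.
$$

Equivalently, $m\ge\tanh(mT_c/T+h)$.

For $h>0$, the function $v\mapsto\tanh(rv+h)-v$ is positive on $[0,m_W)$ and negative on $(m_W,1]$. This proves (16) for $h>0$, and $h\downarrow0$ gives the remaining case. ∎

To make the lower bound explicit, take $h=0$ and $T<T_c$, and write $m_W=\tanh u$. Then $T_c/T=u\coth u$. The inequalities $u\coth u\le1+u^2/3$ and $u\coth u<\cosh u$ give, respectively,

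$$
m_W^2\ge3\,\frac T{T_c}\Big(1-\frac T{T_c}\Big),\qquad m_W^2>1-\Big(\frac T{T_c}\Big)^2. \tag{17}
$$

Thus Theorem 2 improves the bound of [5] at every temperature below $T_c$. The critical amplitude rises from $\sqrt2$ to $\sqrt3$, and the approach to saturation becomes exponential in $1/T$.

## III. Calculation

The general results are now applied to the nearest-neighbor model on $\mathbb Z^d$ and compared with Eq. (1).

### A. two-dimensional Ising model

Here Eq. (1) is Yang's exact formula, so this case serves as a check. With the known value $\delta=15$ [21], Theorems 1 and 2 give $1/10\le\beta\le1/2$, consistent with $\beta=1/8$.

### B. three-dimensional Ising model

Let $\mu_0$ be the infinite-volume free measure at $K_c$ and zero field, and let $G(x)=\mu_0(\sigma_0\sigma_x)$. Put $\Lambda_L=\{-L,\dots,L\}^3$ and $\mathcal B(s)=\sum_{x\in\Lambda_s}G(x)^2$. Let $\bar\sigma_L$ be the average spin in $\Lambda_L$. Two known results are needed.

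* The infrared bound and the Messager–Miracle-Solé inequality [22] give $G(x)\le C_0/|x|$. Consequently $\mathcal B(s)\le C_1s$.
* Li, Mei and Xia [10, Proposition 3.2] prove the following, with no hypothesis on critical exponents. For each $a>0$ there is $c_a>0$ such that, for all integers $L,s\ge1$ and all $0<v\le1$ with $G(se_1)\le av^2$,

$$
\mu_0(\bar\sigma_L\ge v/2)\le\exp\big(-c_aL^3v^4/\mathcal B(s)\big). \tag{18}
$$

**Theorem 3.** *On $\mathbb Z^3$ there is a constant $C<\infty$ such that (2) holds for all $0<T<T_c$. In particular, if $\beta$ exists, then $3/10\le\beta\le1/2$.*

*Proof.* The lower bound follows from (16) and (17).

For the upper bound, choose $a=C_0$ and $s=\lceil v^{-2}\rceil$ in (18). With $N=|\Lambda_L|$, this gives $\mu_0(\bar\sigma_L\ge v)\le e^{-c'Nv^6}$ for all $0<v\le1$ and some $c'>0$. Therefore

$$
\mu_0\big(e^{hN\bar\sigma_L}\big)\le1+hN\int_0^1e^{N(hv-c'v^6)}\,dv\le1+hN\,e^{C_2Nh^{6/5}}.
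$$

By Griffiths' inequality, the left side is at least $Z_L(h)/Z_L(0)$, where $Z_L$ is the partition function of $\Lambda_L$ at $K_c$ with free boundary conditions. Taking logarithms, dividing by $N$ and letting $L\to\infty$ gives

$$
\int_0^hm(K_c,u)\,du\le C_2h^{6/5}.
$$

Since $m$ increases with the field,

$$
m(K_c,h)\le\frac1h\int_h^{2h}m(K_c,u)\,du\le C_3h^{1/5}. \tag{19}
$$

Insert (19) into (14) with $\alpha=\ln(T_c/T)$. For small $\alpha$ this gives

$$
m^*\le C_4\big(\alpha^{3/2}\big)^{1/5}=C_4\,\alpha^{3/10}.
$$

Near $T_c$, $\alpha$ is comparable to $1-T/T_c$. Away from $T_c$ the claim follows from $m^*\le1$ after enlarging $C$. ∎

If the exponent $\eta$ defined by $G(x)=|x|^{-1-\eta+o(1)}$ exists, then $\delta=(5-\eta)/(1+\eta)$ [10, Corollary 1.2]. Theorem 1 then gives

$$
\beta\ge\frac{3(1+\eta)}{2(5-\eta)}.
$$

At the nonrigorous bootstrap value $\eta=0.0363$ [3], the right side is $0.313$, about 4% below the corresponding value of $\beta$.

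Theorem 2 also shows that Eq. (1) is not exact in any dimension $d\ge3$. The upper bound in (16) gives $1-m^*\ge1-\tanh(2d/T)\ge e^{-4d/T}$, whereas $1-m_D=O(e^{-4d(d-1)/T})$ as $T\to0$.

### C. higher-dimensional Ising model

For $d\ge3$, the infrared bound [22] gives $2dK_c\le I_d$, where

$$
I_d=\int_{[-\pi,\pi]^d}\Big(1-\frac1d\sum_i\cos p_i\Big)^{-1}\frac{d^dp}{(2\pi)^d}=1+O(1/d).
$$

At fixed $T/T_c$ and $h$, the two sides of (16) therefore merge as $d\to\infty$. Hence $m_W(T_c/T,h)$ is exactly the infimum of the magnetization over all transitive lattices with a transition. No larger function of $T/T_c$ and $h$ can replace it.

The error at zero field is explicit. For $r>1$, the quantity $x=m_W(r,0)^2$ solves $r=\sum_{j\ge0}x^j/(2j+1)$. Comparing coefficients gives $dr/dx\ge r/3$, so $x$ is 3-Lipschitz in $\ln r$. By (16),

$$
0\le m^*(T)^2-m_W(T_c/T,0)^2\le3\ln I_d\qquad\text{for all }T>0. \tag{20}
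$$

This error tends to zero uniformly in temperature. By contrast, the largest error of Eq. (1) tends to 1. Indeed, at $T=2d$ one has $m^*=0$ by (16), while $m_D\to1$ because $\sinh1>1$.

Finally, for $d\ge5$ one has $m(K_c,h)\le Ch^{1/3}$ [6]. Theorem 1 then returns the exact exponent $\beta=1/2$. Any power larger than $3/2$ in (14) would contradict (17), so that power is optimal as well.

## IV. Conclusion

I represented the Ising model by a network whose weights satisfy an exact balance equation. The thermal source in this equation is linear in a local field, and the nonlinear source is cubic. Bounding the cubic source from below gives $\beta\delta\ge3/2$. Bounding it from above shows that the Curie–Weiss equation of state, written in $T/T_c$, is the optimal universal lower bound on the magnetization.

In three dimensions these results give the enclosure (2) throughout the ordered phase and raise the lower bound on $\beta$ to $3/10$. This last step relies on the estimate (18) from the preprint [10], and its constant $C$ is not explicit. Theorems 1 and 2 are independent of that input. The results do not determine $T_c$ or the exact value of $\beta$ in three dimensions: both $1/3$ and $0.3264$ lie in the proved range.
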